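\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\X}{\mathcal X_M}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title{Blow-up of critical norms of two velocity components\\ for the 3-D Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a smooth finite energy solution $u=(u_h,u_3)$ of the 3-D Navier-Stokes equations on $[0,T)$ continues past $T$ if $u_h\in L^\infty(0,T;BMO^{-1})$ and $u_h(T)\in VMO^{-1}$. Nothing is assumed about $u_3$. This removes the Besov hypothesis from a theorem of Wang and Zhang, and gives the endpoint two-component criterion $u_h\in L^\infty(0,T;L^3)$. We also show that $u\in L^\infty(0,T;\dot B^{-1}_{\infty,q})$ implies regularity for every $q<\infty$. The proofs rest on a Liouville theorem for an anisotropic blow-up limit and on a backward uniqueness argument that needs no decay at spatial infinity.
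\end{abstract}

\section{Introduction}
The velocity $u=(u_h,u_3)$, $u_h=(u_1,u_2)$, and the pressure $\pi$ of a viscous incompressible fluid in $\R^3$ obey the Navier-Stokes equations
\begin{equation}\label{NS}
\p_tu-\Delta u+u\cdot\na u+\na\pi=0,\qquad \dv u=0,\qquad u|_{t=0}=u_0.
\end{equation}
By a \emph{smooth solution on $[0,T)$}, $T<\infty$, we mean a solution with $u\in C([0,T);H^k(\R^3))$ for all $k$ and $\pi=(-\Delta)^{-1}\p_i\p_j(u_iu_j)$. Every strong solution of finite energy is of this kind after a shift in time. We write $u(T)$ for the weak $L^2$ limit of $u(t)$ as $t\uparrow T$.

The equations are preserved by the scaling
\begin{equation}\label{scaling}
u\mapsto\lambda u(\lambda x,\lambda^2t),\qquad \pi\mapsto\lambda^2\pi(\lambda x,\lambda^2t),
\end{equation}
and a norm is called critical if it is invariant under this scaling. The usual examples form the chain
\[
L^3\hookrightarrow\dot B^{-1+3/p}_{p,q}\hookrightarrow VMO^{-1}\hookrightarrow BMO^{-1}\hookrightarrow\dot B^{-1}_{\infty,\infty}\qquad(3<p,q<\infty).
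\]
Escauriaza, Seregin and \v Sver\'ak \cite{ESS} proved that a solution bounded in $L^3$ does not blow up, and Gallagher, Koch and Planchon \cite{GKP} proved the same for $\dot B^{-1+3/p}_{p,q}$ with $3<p,q<\infty$. Wang and Zhang \cite{WZ} obtained regularity under the three conditions
\begin{equation}\label{WZ}
u_3\in L^\infty(0,T;\dot B^{-1+3/p}_{p,q}),\qquad u_h\in L^\infty(0,T;BMO^{-1}),\qquad u_h(T)\in VMO^{-1},
\end{equation}
again with $3<p,q<\infty$.

Later, Albritton \cite{A} showed that the bound in \cite{GKP} is needed only along a sequence of times. Albritton and Barker \cite{AB1} reached $q=\infty$, $p<\infty$, under a vanishing condition on $u(T)$. Tao \cite{Tao} made \cite{ESS} quantitative, and Barker and Prange \cite{BP} found a logarithmic blow-up rate of the $L^3$ norm for solutions bounded in $L^{3,\infty}$. At $p=\infty$, Seregin and Zhou \cite{SZ} proved that a bound in $\dot B^{-1}_{\infty,\infty}$ permits only type I singularities. Each of these results restricts all three components. For $u_h$ alone, the Serrin condition $u_h\in L^q_tL^p_x$, $\frac2q+\frac3p=1$, is known to suffice when $p>3$; see Bae and Choe \cite{BC}, and \cite{BW,WZZ} for local criteria. To our knowledge the endpoint $p=3$ has remained open. This leads to the question:

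\medskip
\noindent{\bf Is the Besov condition on $u_3$ in \eqref{WZ} needed at all?}
\medskip

Our main result is that it can be deleted.

\begin{Theorem}\label{thm:main}
Let $u$ be a smooth solution of \eqref{NS} on $[0,T)$. If
\[
u_h\in L^\infty(0,T;BMO^{-1}(\R^3))\quad\text{and}\quad u_h(T)\in VMO^{-1}(\R^3),
\]
then $u$ extends smoothly past $T$.
\end{Theorem}

It is contained in the following more precise statement, where $\Delta_j$ are the Littlewood-Paley projections.

\begin{Theorem}\label{thm:rate}
Let $u$ be a smooth solution on $[0,T)$ that does not extend past $T$. Assume that
\[
\text{either}\quad u_h\in L^\infty(0,T;BMO^{-1})\quad\text{or}\quad u\in L^\infty(0,T;\dot B^{-1}_{\infty,\infty}).
\]
Then $\limsup_{j\to+\infty}2^{-j}\|\Delta_ju_h(T)\|_{L^\infty}>0$. Moreover, for each $1\le q<\infty$ there is $c>0$ such that
\[
\|u_h(t)\|_{\dot B^{-1}_{\infty,q}}\ge c\,|\log(T-t)|^{1/q}\qquad\text{for all $t$ close to $T$}.
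\]
\end{Theorem}

\begin{Corollary}\label{cor}
A smooth solution on $[0,T)$ extends past $T$ in each of the following cases:
\begin{enumerate}
\item $u_h\in L^\infty(0,T;L^3)$, or $u_h\in L^\infty(0,T;\dot B^{-1+3/p}_{p,q})$ for some $3<p,q<\infty$;
\item $u\in L^\infty(0,T;\dot B^{-1}_{\infty,q})$ for some $q<\infty$.
\end{enumerate}
\end{Corollary}

\begin{Remark}
For finite energy solutions, the criteria of \cite{ESS,GKP} therefore hold with two components, and that of \cite{GKP} extends to $p=\infty$.

We do not remove the condition at time $T$, nor do we reach $q=\infty$. Either step would exclude all singularities with $|u|\le C/(|x|+\sqrt{T-t})$, since these are bounded in $L^{3,\infty}\subset BMO^{-1}$. This is the natural bound for discretely self-similar blow-up, of which Alp\"oge and Buckmaster have announced a computer-assisted construction; see the account in \cite[Section 1.3]{NGS}. We make no use of that announcement. We also leave open whether the first condition in \eqref{WZ} suffices by itself; see \cite{CW,WWZ} for one-component criteria.
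\end{Remark}

Like \cite{ESS,WZ}, we argue by blow-up and backward uniqueness. In \cite{WZ} the condition on $u_3$ is used twice: to bound the scaled energies, and to make the blow-up limit regular near spatial infinity. We replace these two uses by two new results. The first says that the horizontal velocity controls the vertical one.

\begin{Theorem}\label{thm:vertical}
If a smooth solution on $[0,T)$ satisfies $u_h\in L^\infty(0,T;BMO^{-1})$, then $u\in L^\infty(0,T;\dot B^{-1}_{\infty,\infty})$.
\end{Theorem}

The second is an interior regularity criterion. For $z=(x,t)$ put $Q_r(z)=B_r(x)\times(t-r^2,t)$ and
\[
C(u,r,z)=r^{-2}\int_{Q_r(z)}|u|^3,\qquad D(\pi,r,z)=r^{-2}\int_{Q_r(z)}|\pi|^{3/2}.
\]
The center is omitted when it is the origin. We measure a field $g(x)$ at scale $r$ by the weak, scaling invariant quantity
\[
N(g,r)=r^{-4}\sup\Big\{\Big|\int g\cdot\varphi\,dx\Big|:\ \varphi\in C_c^\infty(B_r),\ \|\na^2\varphi\|_{L^\infty}\le1\Big\}.
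\]

\begin{Theorem}\label{thm:interior}
For every $M$ there is $\varepsilon\in(0,1)$ with the following property. Let $(u,\pi)$ be a suitable weak solution in $Q_1$ such that
\begin{equation}\label{typeI}
C(u,r,z)+D(\pi,r,z)\le M
\end{equation}
whenever $Q_r(z)\subset Q_1$. If $N(u_h(\cdot,0),r)\le\varepsilon$ for one $r\in(0,\varepsilon]$, then $(0,0)$ is a regular point.
\end{Theorem}

To prove Theorem \ref{thm:vertical}, we observe that incompressibility forces a large $u_3$ to vary slowly in $x_3$. After rescaling $x_3$, the pressure disappears in the limit. We obtain a scalar equation with a defect term, and the energy inequality gives this term a favorable sign.

In Theorem \ref{thm:interior} the blow-up limit is not known to be regular in any exterior domain or half-space, so the backward uniqueness theorems of \cite{ESS} do not apply. We instead start from one regular point and enlarge the regular region continuously. The tool is a Carleman estimate on balls with moving boundary, proved in the Appendix.

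\section{Classical interior regularity results}

\begin{Definition}
A pair $(u,\pi)$ is a suitable weak solution in $\Omega\times(-T,0)$ if $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $\pi\in L^{3/2}$, the equations hold in distributions, and
\[
\int|u(t)|^2\varphi\,dx+2\int_{-T}^t\!\int|\na u|^2\varphi\le\int_{-T}^t\!\int|u|^2(\p_t\varphi+\Delta\varphi)+(|u|^2+2\pi)u\cdot\na\varphi
\]
for a.e. $t$ and all smooth $\varphi\ge0$ vanishing near the parabolic boundary. A point of $\Omega\times(-T,0]$ is regular if $u$ is bounded in a relative neighborhood of it, and singular otherwise.
\end{Definition}

We always use the representative that is weakly continuous in time up to $t=0$. Near a regular point all spatial derivatives of $u$ are bounded \cite{Serrin}. By the vorticity equation, $\omega=\na\times u$ and its spatial derivatives are then Lipschitz in $(x,t)$, up to the final time.

The next two statements can be found in \cite{CKN,ESS,Seregin}.

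\begin{Proposition}\label{prop:CKN}
There are absolute constants $\varepsilon_0,c_k>0$ such that a suitable weak solution in $Q_r(z)$ with $C(u,r,z)+D(\pi,r,z)\le\varepsilon_0$ satisfies $|\na^ku|\le c_kr^{-1-k}$ in $Q_{r/2}(z)$ for all $k\ge0$. For any suitable weak solution, the set of times at which there is a singular point has measure zero.
\end{Proposition}

\begin{Lemma}\label{lem:basic}
For a suitable weak solution in $Q_R$ and $0<r\le R$,
\begin{gather}
\sup_{-R^2/4\le t\le0}R^{-1}\int_{B_{R/2}}|u(t)|^2dx\le C\big(1+C(u,R)+D(\pi,R)\big),\label{LE}\\
D(\pi,r)\le C\Big(\frac rR\,D(\pi,R)+\frac{R^2}{r^2}\,C(u,R)\Big).\label{PD}
\end{gather}
\end{Lemma}

Compactness and the persistence of singularities are due to Lin \cite{Lin} and to Rusin and \v Sver\'ak \cite{RS}; see \cite[Lemma 2.2, Proposition 2.3]{AB2}.

\begin{Lemma}\label{lem:compact}
Let $(u^n,\pi^n)$ be suitable weak solutions in $Q_R$, bounded in $L^3\times L^{3/2}$. A subsequence converges to a suitable weak solution $(u,\pi)$ in the following sense: for each $r<R$, $u^n\to u$ in $L^3(Q_r)$, $\pi^n\rightharpoonup\pi$ in $L^{3/2}(Q_r)$, and $u^n(\cdot,0)\rightharpoonup u(\cdot,0)$ in $L^2(B_r)$. If $(0,0)$ is singular for every $u^n$, it is singular for $u$.
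\end{Lemma}

(The convergence at $t=0$ follows from \eqref{LE} and the equation.) We also use two linear facts: the interior estimate given by parabolic $L^p$ theory \cite{LSU}, and spatial unique continuation \cite[Theorem 4.1]{ESS}.

\begin{Lemma}\label{lem:linear}
Let $\omega,\na\omega,\na^2\omega,\p_t\omega$ be bounded and $|\p_t\omega-\Delta\omega|\le K(|\omega|+|\na\omega|)$ in a cylinder $Q$.
\begin{enumerate}
\item If $Q=Q_1$, then $|\omega|+|\na\omega|\le C(K)\|\omega\|_{L^2(Q_1)}$ in $Q_{1/2}$.
\item If $Q=B_R\times(-\eta,0)$ and $\omega=0$ in $B_r\times(-\eta,0)$ for some $r>0$, then $\omega(\cdot,0)=0$ in $B_R$.
\end{enumerate}
\end{Lemma}

\section{BMO and Besov spaces}

The space $BMO^{-1}$ consists of the distributions $f=\dv U$ with $U\in BMO$ \cite{KT}. One may take $U=\na\Delta^{-1}f$, and then $\|U\|_{BMO}\le C\|f\|_{BMO^{-1}}$. For $VMO^{-1}$ we require $U$ to lie in the closure of $C_c^\infty$ in $BMO$. Put
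\[
\alpha_j(f)=2^{-j}\|\Delta_jf\|_{L^\infty},\qquad\|f\|_{\dot B^{-1}_{\infty,q}}=\|(\alpha_j(f))_{j\in\mathbb Z}\|_{\ell^q}.
\]
Since $\alpha_j(\dv U)\le C\|U\|_{BMO}$, approximation gives
\begin{equation}\label{VMO}
\lim_{j\to+\infty}\alpha_j(f)=0\qquad\text{for } f\in VMO^{-1}.
\end{equation}

Fix a radial $\chi\in C_c^\infty(B_1)$ with $\chi\ge0$ and $\int\chi=1$. Set $\chi_r=r^{-3}\chi(\cdot/r)$, $S_rf=\chi_r*f$ and
\[
\|f\|_*=\sup_{r>0}r\|S_rf\|_{L^\infty}.
\]
This is an equivalent norm on $\dot B^{-1}_{\infty,\infty}$, and $\|\na S_rf\|_{L^\infty}\le Cr^{-2}\|f\|_*$. We refer to \cite{BCD} for these spaces.

We begin with a local form of the refined Sobolev inequality of G\'erard, Meyer and Oru \cite{GMO}.

\begin{Lemma}\label{lem:L4}
For smooth $f$ and any ball,
\[
\int_{B_r(x)}|f|^4\le C\|f\|_*^2\int_{B_{2r}(x)}|\na f|^2+Cr^{-1}\|f\|_*^4.
\]
\end{Lemma}
\begin{proof}
Let $g$ be the maximal function of $1_{B_{2r}(x)}|\na f|$. On $B_r(x)$, for $\sigma\le r$,
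\[
|f|\le|f-S_\sigma f|+|S_\sigma f|\le C\sigma g+\sigma^{-1}\|f\|_*.
\]
Optimizing in $\sigma$ gives $|f|^2\le C\|f\|_*g+Cr^{-2}\|f\|_*^2$. Now apply the maximal theorem in $L^2$.
\end{proof}

\begin{Lemma}\label{lem:BMO}
Let $f,g$ be smooth and $\|f\|_{BMO^{-1}}\le m$.
\begin{enumerate}
\item We can write $f=a+\dv\Psi$, linearly in $f$, with $|a|\le Cm$ and $\|\Psi\|_{L^s(B_1(x))}\le C_sm$ for all $x$ and all $s<\infty$.
\item For all $x$ and $\sigma>0$,
\[
|S_\sigma(fg)-S_\sigma f\,S_\sigma g|^2(x)\le Cm^2\sigma^{-3}\int_{B_\sigma(x)}|\na g|^2.
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
For the first part take $a=S_1f$, $\Psi=U-S_1U$, and use the John-Nirenberg inequality. For the second, let $U_B$ be the mean of $U$ on $B=B_\sigma(x)$. The commutator equals
\[
-\int(U(x')-U_B)\cdot\na_{x'}\big[\chi_\sigma(x-x')\big(g(x')-S_\sigma g(x)\big)\big]dx'.
\]
We conclude from $\|U-U_B\|_{L^2(B)}\le Cm\sigma^{3/2}$ and Poincar\'e's inequality $\|g-S_\sigma g(x)\|_{L^2(B)}\le C\sigma\|\na g\|_{L^2(B)}$.
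\end{proof}

\begin{Lemma}\label{lem:N}
For $f\in L^2$ and $k\in\mathbb Z$ we have $N(f,2^{-k})\le C\sum_j2^{-|j-k|}\alpha_j(f)$.
\end{Lemma}
\begin{proof}
Let $r=2^{-k}$ and let $\varphi$ be admissible in the definition of $N(f,r)$. With $\tilde\Delta_j=\Delta_{j-1}+\Delta_j+\Delta_{j+1}$ we have $\|\tilde\Delta_j\varphi\|_{L^1}\le Cr^3\min(r^2,2^{-2j})$. Insert this in $\int f\cdot\varphi=\sum_j\int\Delta_jf\cdot\tilde\Delta_j\varphi$.
\end{proof}

\section{Blow-up of the critical norms}

Here we deduce Theorems \ref{thm:main} and \ref{thm:rate} from Theorems \ref{thm:vertical} and \ref{thm:interior}. We first bound the scaled energy. We do so on cylinders of arbitrary aspect ratio, because Section \ref{sec:vertical} requires tall ones.

Let $u$ be a smooth solution on $[0,T)$. Fix $T'<T$ and $H\ge1$, and put
\[
P_r(x_0)=\{x:\ |x_h-x_{0,h}|<r,\ |x_3-x_{0,3}|<Hr\},
\]
\[
[g]_{s,\nu}=\sup_{r>0,\ x_0\in\R^3,\ t_0\le T'}r^\nu\Big(\frac1{Hr^5}\int_{t_0-r^2}^{t_0}\int_{P_r(x_0)}|g|^s\Big)^{1/s},
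\]
where $g$ is extended by zero to $t<0$. The constants in the next two lemmas do not depend on $H$ or $T'$. The quantity $[\na u]_{2,2}$ is finite: use the boundedness of $\na u$ on $[0,T']$ for $r\le1$, and the energy identity for $r\ge1$. Covering $P_r$ by $O(H)$ balls of radius $r$ with bounded overlap, we get from Lemma \ref{lem:L4}
\begin{equation}\label{L4}
[g]_{4,1}^2\le Cg_*\big([\na g]_{2,2}+g_*\big),\qquad g_*=\sup_{t\le T'}\|g(t)\|_*.
\end{equation}

\begin{Lemma}\label{lem:pressure}
Let $X=[u]_{4,1}^2$ and $Y=[u_h]_{4,1}[\na u]_{2,2}$. Then
\[
[\pi]_{2,2}\le CX,\qquad[\na\pi]_{4/3,3}\le CY,\qquad[\pi]_{4/3,2}\le CX^{1/3}Y^{2/3}.
\]
\end{Lemma}
\begin{proof}
Since $\dv u=0$,
\[
-\Delta\pi=\sum_{i,l}\p_iu_l\,\p_lu_i-(\dv u)^2=2\sum_{i<l}\big(\p_l(u_i\p_iu_l)-\p_i(u_i\p_lu_l)\big)=:\dv F.
\]
In the last sum $i\in\{1,2\}$. Hence $|F|\le C|u_h||\na u|$ and $[F]_{4/3,3}\le CY$.

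By scaling and translation it suffices to consider $r=1$, $x_0=0$. Write $\|g\|_s^s=H^{-1}\int_{t_0-1}^{t_0}\int_{P_1}|g|^s$, and let $A_Rg(x)$ be the mean of $|g|$ on $B_R(x)$, where $R\ge1$. We have $P_1+B_R\subset P_{2R}$ and $|P_1\cap B_R(x)|\le CR$. So Jensen's inequality and Fubini's theorem give
\begin{equation}\label{avg}
\|A_Rg\|_s^s\le\frac C{HR^2}\int_{t_0-1}^{t_0}\int_{P_{2R}}|g|^s\le CR^{3-s\nu}[g]_{s,\nu}^s.
\end{equation}
Decompose the Newton kernel smoothly as $\sum_{j\ge0}\Gamma_j$, with $\Gamma_j$ supported in $B_{2^j}$ and $|\na^k\Gamma_j|\le C2^{-j(1+k)}$ for $j\ge1$. Then $\pi=\sum\pi_j$, where
\[
\pi_j=\Gamma_j*\p_i\p_l(u_iu_l)=\Gamma_j*\dv F.
\]
For $j\ge1$ we have $|\pi_j|\le CA_{2^j}|u|^2$ and $|\pi_j|+2^j|\na\pi_j|\le C2^jA_{2^j}F$. By \eqref{avg},
\[
\|\pi_j\|_2\le C2^{-j/2}X,\qquad\|\pi_j\|_{4/3}+2^j\|\na\pi_j\|_{4/3}\le C2^{j/4}Y.
\]
For $j=0$ these bounds follow from the Calder\'on-Zygmund theorem and $\na\Gamma_0\in L^1$. Now sum over $j$, using $\sum_j\min(2^{-j/2}X,2^{j/4}Y)\le CX^{1/3}Y^{2/3}$.
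\end{proof}

The first part of the next lemma is due to Seregin and Zhou \cite{SZ}.

\begin{Lemma}\label{lem:energy}
\begin{enumerate}
\item If $u\in L^\infty(0,T;\dot B^{-1}_{\infty,\infty})$, then for some $M$ the bound \eqref{typeI} holds on all cylinders in $\R^3\times(0,T)$.
\item Suppose that $\|u_h(t)\|_{BMO^{-1}}\le m$ for $t<T$. There are $H_0$ and $C$, depending only on $m$ and $\|u_0\|_{L^3}$, such that if $H:=\sup_{t\le T'}\|u(t)\|_*\ge H_0$, then with this aspect ratio
\[
[\na u]_{2,2}+[u]_{4,1}\le CH,\qquad[u_h]_{4,1}\le CH^{1/2},\qquad[\pi]_{4/3,2}+[\na\pi]_{4/3,3}\le CH^{5/3}.
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
Put $K=H+[\na u]_{2,2}$ and $\Pi=|u|^2+2\pi$. All the norms involved are invariant under scaling, so we again take $r=1$, $x_0=0$. Let $\varphi$ be a cutoff that equals one on $P_1\times(t_0-1,t_0)$ and vanishes near the parabolic boundary of $P_2\times(t_0-4,t_0)$, with bounded derivatives and $|\p_3\varphi|\le C/H$. The local energy identity on $(0,t_0)$ gives
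\begin{equation}\label{energy}
\frac1H\iint|\na u|^2\varphi\le C\|u_0\|_{L^3}^2+CX+\frac1H\Big|\iint\Pi u_3\p_3\varphi\Big|+\frac1H\Big|\iint\Pi u_h\cdot\na_h\varphi\Big|.
\end{equation}

In the first case take $H=1$. By \eqref{L4} and Lemma \ref{lem:pressure}, $X+[\pi]_{2,2}\le CK$. The supremum of \eqref{energy} over all cylinders yields $K^2\le CK^{3/2}$. Thus $[u]_{4,1}+[\pi]_{2,2}\le C$ uniformly in $T'$, which implies \eqref{typeI}.

In the second case \eqref{L4} gives $X\le CHK$ and $[u_h]_{4,1}\le CK^{1/2}$. Since $1\le H\le K$, Lemma \ref{lem:pressure} gives
\[
Z:=[\pi]_{4/3,2}+[\na\pi]_{4/3,3}\le C(H^{1/3}K^{4/3}+K^{3/2})\le CH^{1/6}K^{3/2}.
\]
The vertical flux in \eqref{energy} is at most
\[
CH^{-1}(X+Z)X^{1/2}\le C(H^{1/2}K^{3/2}+H^{-1/3}K^2).
\]
In the horizontal flux write $u_h=a+\dv\Psi$ by Lemma \ref{lem:BMO}, integrate by parts, and estimate $\Psi$ in $L^4$. The result is at most
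\[
C\big([\Pi]_{4/3,2}+[\na\Pi]_{4/3,3}\big)\le C(X+X^{1/2}K+Z)\le CH^{1/2}K^{3/2}.
\]
Therefore $K^2\le C(H^{1/2}K^{3/2}+H^{-1/3}K^2)$. For large $H$ this gives $K\le CH$, and the stated bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
\textbf{Step 1.} The final time. By Theorem \ref{thm:vertical} and Lemma \ref{lem:energy}, either hypothesis implies \eqref{typeI} on all cylinders in $\R^3\times(0,T)$.

The energy identity gives $u\in L^3$ and $\pi\in L^{3/2}$ on $\R^3\times(0,T)$. By Proposition \ref{prop:CKN}, $u$ is bounded for large $|x|$ and $t$ near $T$. A bounded solution can be continued, so there is a singular point at time $T$, say $(0,T)$. After rescaling, Theorem \ref{thm:interior} provides $\varepsilon>0$ and $r_0\in(0,\sqrt T)$ with
\[
N(u_h(T),r)\ge\varepsilon\qquad\text{for all }r\le r_0.
\]
The sequence $\alpha_j(u_h(T))$ is bounded, so by Lemma \ref{lem:N} it cannot tend to zero as $j\to+\infty$.

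\textbf{Step 2.} Earlier times. For $T-t\le r^2\le r_0^2$, the equation and \eqref{typeI} give
\[
N(u_h(T)-u_h(t),r)\le Cr^{-4}\int_t^T\!\!\int_{B_r}\big(|u|+r|u|^2+r|\pi|\big)\le C\Big(\frac{T-t}{r^2}\Big)^{1/3}.
\]
Hence $N(u_h(t),r)\ge\varepsilon/2$ for $C'\sqrt{T-t}\le r\le r_0$. By Lemma \ref{lem:N} and Young's inequality, for $t$ near $T$,
\[
c|\log(T-t)|\le\sum_kN(u_h(t),2^{-k})^q\le C\|u_h(t)\|^q_{\dot B^{-1}_{\infty,q}}.\qedhere
\]
\end{proof}

Theorem \ref{thm:main} follows from Theorem \ref{thm:rate} and \eqref{VMO}. Corollary \ref{cor} follows from the logarithmic lower bound and the embeddings $L^3\hookrightarrow\dot B^{-1+3/p}_{p,q}\hookrightarrow BMO^{-1}\cap\dot B^{-1}_{\infty,q}$ for $3<p,q<\infty$.

\section{Control of the vertical velocity}\label{sec:vertical}

\begin{proof}[Proof of Theorem \ref{thm:vertical}]
Constants may depend on $\|u_0\|_{L^3}$ and on the $BMO^{-1}$ bound for $u_h$. Local bounds and local convergence refer to every cylinder $Q_R$.

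Suppose that $H_n=\sup_{t\le T_n}\|u(t)\|_*\to\infty$ for some $T_n\uparrow T$. Choose $x_n$, $r_n$ and $t_n\le T_n$ with
\begin{equation}\label{choice}
r_n|S_{r_n}u(x_n,t_n)|\ge H_n/2.
\end{equation}
Then $t_n\to T$. Also $r_n\to0$, because $|S_ru|\le Cr^{-3/2}\|u_0\|_{L^2}$. Let
\[
u^n(x,t)=r_nu(x_n+r_nx,t_n+r_n^2t),\qquad -t_n/r_n^2\le t\le0,
\]
and let $\pi^n$ be the corresponding pressure.

\medskip
\textbf{Step 1.} Anisotropic rescaling and compactness. Put $x=(y_h,H_ny_3)$ and regard
\[
V^n=H_n^{-1}u^n,\quad w^n=V^n_3,\quad b^n=u^n_h,\quad p^n=H_n^{-2}\pi^n,\quad e^n=\tfrac12|V^n|^2
\]
as functions of $(y,t)$. From now on derivatives are taken in $y$. With $\na^n=(\na_h,H_n^{-1}\p_3)$ and $\Delta^n=\na^n\cdot\na^n$, we have
\begin{gather}
\dv_hb^n+\p_3w^n=0,\label{n1}\\
\p_tw^n+\dv_h(b^nw^n)+\p_3\big((w^n)^2+p^n\big)-\Delta^nw^n=0,\label{n2}\\
\p_te^n+\dv_h\big(b^n(e^n+p^n)\big)+\p_3\big(w^n(e^n+p^n)\big)-\Delta^ne^n=-|\na^nV^n|^2.\label{n3}
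\end{gather}
The second part of Lemma \ref{lem:energy} gives
\begin{equation}\label{n4}
\int_{Q_R}|\na^nV^n|^2+|V^n|^4\le CR,\qquad V_h^n\to0\ \text{in }L^4_{loc},\qquad p^n,\na^np^n\to0\ \text{in }L^{4/3}_{loc}.
\end{equation}
By Lemma \ref{lem:BMO}, $b^n=a^n+\na^n\cdot\Psi^n$, where $|a^n|\le C$ and the $2\times3$ matrices $\Psi^n$ are bounded in $L^s_{loc}$ for every $s<\infty$. For scalar $g$,
\begin{equation}\label{prod}
b^ng=a^ng+\na^n\cdot(\Psi^ng)-\Psi^n\na^ng.
\end{equation}

Along a subsequence $w^n\rightharpoonup w$ in $L^4_{loc}$, with $\na_hw\in L^2_{loc}$. Let $S^n_\sigma$ be the operator $S_\sigma$ written in the variable $y$. Let $g_\sigma$ denote the convolution of $g$, in $y_h$ only, with $\sigma^{-2}\bar\chi(\cdot/\sigma)$, where $\bar\chi=\int\chi\,dx_3$. If $g^n\to g$ in distributions, then $S^n_\sigma g^n\to g_\sigma$ in distributions. Moreover,
\begin{equation}\label{n5}
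|S^n_\sigma w^n|\le\sigma^{-1},\qquad|S^n_\sigma b^n|\le C\sigma^{-1},\qquad|\na_yS^n_\sigma w^n|\le C\sigma^{-2}.
\end{equation}
The bound for the $y_3$ derivative comes from \eqref{n1} and $\|u^n_h\|_*\le C$.

By \eqref{n2}, \eqref{n4} and \eqref{prod}, for $\varphi\in C_c^2(B_R)$ and $t,t'\in[-R^2,0]$,
\[
\Big|\int(w^n(t)-w^n(t'))\varphi\,dy\Big|\le C_R|t-t'|^{1/4}\|\varphi\|_{C^2}.
\]
The same holds for $S^n_\sigma w^n$ when $\sigma\le1$. Together with the Lipschitz bound in \eqref{n5}, this makes $S^n_\sigma w^n$ equicontinuous in $(y,t)$ for fixed $\sigma$. Thus $S^n_\sigma w^n\to w_\sigma$ uniformly on each $\overline{Q_R}$. Since
\[
\|w^n-S^n_\sigma w^n\|_{L^2(Q_R)}\le\sigma\|\na^nw^n\|_{L^2(Q_{R+1})},
\]
we get $w^n\to w$ in $L^2_{loc}$, hence in $L^s_{loc}$ for all $s<4$. The limit satisfies
\begin{equation}\label{wb}
\int_{Q_R}|w|^4\le CR,\qquad|w_\sigma|\le\sigma^{-1},\qquad|\na_yw_\sigma|\le C\sigma^{-2}\qquad(R,\sigma>0).
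\end{equation}

\medskip
\textbf{Step 2.} The limit equations. Pass to weak limits $a$ of $a^n$ and $\Psi$ of the first two columns of $\Psi^n$. Then $b^n\to b=a+\dv_h\Psi$ in distributions. For $g,\na_hg\in L^{4/3}_{loc}$ we define
\[
bg=ag+\dv_h(\Psi g)-\Psi\na_hg.
\]
After a further extraction, define the defect $f$ by
\[
\Psi^n\na^nw^n\rightharpoonup\Psi\na_hw-f\qquad\text{in }L^{3/2}_{loc}.
\]
By \eqref{n4}, $\Psi^n\na^ne^n-w^n\Psi^n\na^nw^n\to0$ in $L^1_{loc}$. So \eqref{prod} and the strong convergence of $w^n$ in $L^3_{loc}$ give, in distributions,
\[
b^nw^n\to bw+f,\qquad b^ne^n\to be+wf,\qquad b^np^n\to0,\qquad\text{where } e=w^2/2.
\]
Hence $\dv_hb+\p_3w=0$ and
\begin{gather}
\p_tw+\dv_h(bw+f)+\p_3(w^2)-\Delta_hw=0,\label{l1}\\
\p_te+\dv_h(be+wf)+\p_3(we)-\Delta_he\le-|\na_hw|^2.\label{l2}
\end{gather}

Next consider
\[
\tau_\sigma=(bw+f)_\sigma-b_\sigma w_\sigma=\lim_{n\to\infty}\big(S^n_\sigma(b^nw^n)-S^n_\sigma b^n\,S^n_\sigma w^n\big).
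\]
By Lemma \ref{lem:BMO} and \eqref{n4}, $\|\tau_\sigma\|_{L^2(Q_R)}^2\le CR$ for $\sigma\le1\le R$. From the definition of the product, $b_\sigma w_\sigma\to bw$ in distributions as $\sigma\to0$. Therefore
\begin{equation}\label{tau}
\tau_\sigma\rightharpoonup f\quad\text{in }L^2_{loc},\qquad\|f\|_{L^2(Q_2)}\le C.
\end{equation}

\medskip
\textbf{Step 3.} The sign of the defect. We claim that for $G\in C^2(\R)$ with $G''$ bounded,
\begin{multline}\label{ren}
\p_tG(w)+\dv_h\big(bG(w)+G'(w)f\big)+\p_3\big(wG(w)\big)-\Delta_hG(w)\\
=G''(w)\big(f\cdot\na_hw-|\na_hw|^2\big).
\end{multline}
The argument is a commutator computation in the spirit of \cite{DL,DR}. Put $\kappa_\sigma=(w^2)_\sigma-w_\sigma^2\in L^2_{loc}$. Mollifying \eqref{l1} gives
\[
\p_tw_\sigma+b_\sigma\cdot\na_hw_\sigma+w_\sigma\p_3w_\sigma-\Delta_hw_\sigma=-\dv_h\tau_\sigma-\p_3\kappa_\sigma.
\]
The field $(b_\sigma,w_\sigma)$ is bounded and divergence free. Locally $w_\sigma\in L^2_tH^1_y$ and $\p_tw_\sigma\in L^2_tH^{-1}_y$, so the chain rule applies. With $G,G',G''$ evaluated at $w_\sigma$,
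\begin{multline*}
\p_tG+\dv_h(b_\sigma G+G'\tau_\sigma)+\p_3(w_\sigma G+G'\kappa_\sigma)-\Delta_hG\\
=G''\big(\tau_\sigma\cdot\na_hw_\sigma-|\na_hw_\sigma|^2\big)+G''\kappa_\sigma\p_3w_\sigma.
\end{multline*}
As $\sigma\to0$ we have, locally, $w_\sigma\to w$ in $L^4$, $\na_hw_\sigma\to\na_hw$ and $\kappa_\sigma\to0$ in $L^2$, and $(a_\sigma,\Psi_\sigma)\to(a,\Psi)$ in every $L^s$, $s<\infty$. With \eqref{tau}, this identifies the limit of every term but the last. For that term, write
\[
\sigma^{-2}\kappa_\sigma=\frac12\iint\bar\chi(\xi)\bar\chi(\xi')\Big|\frac{w(y_h-\sigma\xi,y_3,t)-w(y_h-\sigma\xi',y_3,t)}\sigma\Big|^2d\xi\,d\xi'.
\]
Because $\na_hw\in L^2_{loc}$, this converges strongly in $L^1_{loc}$, and so does $G''(w_\sigma)\sigma^{-2}\kappa_\sigma$. The remaining factor $\sigma^2\p_3w_\sigma$ is bounded by \eqref{wb} and tends to zero in distributions, hence weakly-$*$ in $L^\infty$. So the last term tends to zero in distributions, and \eqref{ren} is proved.

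Taking $G(w)=w^2/2$ and comparing with \eqref{l2}, we find
\begin{equation}\label{sign}
f\cdot\na_hw\le0\qquad\text{a.e.}
\end{equation}

\medskip
\textbf{Step 4.} A Liouville theorem. Define $G$ by $G(0)=G'(0)=0$ and $G''(w)=\min(|w|,j)$, where $j\ge1$. Then
\[
0\le G\le|w|^3,\qquad|G'|\le w^2,\qquad|G'|^2\le|w|^3G''.
\]
Test \eqref{ren} with $\varphi^2$, where $\varphi=1$ on $Q_1$ and $\varphi$ vanishes near the parabolic boundary of $Q_2$. This is justified by inserting a decreasing cutoff near $t=0$, whose contribution has a favorable sign. Using \eqref{sign},
\[
\int G''|\na_hw|^2\varphi^2\le C\int_{Q_2}\Big((1+|\Psi|)|w|^3+w^2|f|+w^4+|\Psi||G'||\na_hw|\varphi\Big).
\]
By Young's inequality, the last term can be absorbed at the cost of $C\int_{Q_2}|\Psi|^2|w|^3$. Let $j\to\infty$. H\"older's inequality, \eqref{wb} and \eqref{tau} give
\[
\int_{Q_1}|w||\na_hw|^2\le C\|w\|_{L^4(Q_2)}^2.
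\]
So far \eqref{choice} has been used only to ensure that $t_n/r_n^2\to\infty$. Replacing $r_n$ by $Rr_n$ replaces $w$ by $Rw(Ry,R^2t)$ and changes no constant. Consequently
\begin{equation}\label{cac}
\int_{Q_R}|w||\na_hw|^2\le C\Big(R^{-1}\int_{Q_{2R}}w^4\Big)^{1/2}\le C\qquad\text{for all }R>0.
\end{equation}

For $\lambda>0$ put $g=(|w|-\lambda)_+\operatorname{sgn}w$ and $\sigma=1/\lambda$. Since $|w-g|\le\lambda$, \eqref{wb} gives $|g_\sigma|\le2\lambda$. Thus $|g-g_\sigma|>\lambda$ wherever $|w|>4\lambda$. On $\R^3\times(-\infty,0)$ we obtain
\[
|\{|w|>4\lambda\}|\le\lambda^{-2}\|g-g_\sigma\|_{L^2}^2\le\lambda^{-4}\int_{\{|w|>\lambda\}}|\na_hw|^2.
\]
Multiplying by $\lambda^4$ and integrating in $\lambda$ yields
\begin{equation}\label{L5}
\int_{\R^3\times(-\infty,0)}|w|^5\le C\int_{\R^3\times(-\infty,0)}|w||\na_hw|^2<\infty.
\end{equation}
For fixed $R_0$, H\"older's inequality bounds $R^{-1}\int_{Q_{2R}\setminus Q_{R_0}}w^4$ by $C\|w\|^4_{L^5(Q_{R_0}^c)}$. Hence $R^{-1}\int_{Q_{2R}}w^4\to0$ as $R\to\infty$. Now \eqref{cac} and \eqref{L5} show that $w=0$.

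By the uniform convergence in Step 1, $S_1^nw^n(0,0)\to0$. But \eqref{choice} and \eqref{n5} give $|S^n_1w^n(0,0)|\ge\frac12-C/H_n$. This contradiction proves the theorem.
\end{proof}

\section{New interior regularity criterion}

\subsection{Proof of the criterion}

Let $\X$ be the class of pairs $(v,\pi)$ on $\R^3\times(-\infty,0)$ that are suitable weak solutions in every $Q_R$ and satisfy \eqref{typeI} on all cylinders. It is invariant under \eqref{scaling} and under moving the origin to any point $(x_0,t_0)$ with $t_0\le0$. It is compact in the sense of Lemma \ref{lem:compact}. By \eqref{LE},
\begin{equation}\label{morrey}
\int_{B_r(x)}|v(t)|^2\le C(M)r\qquad\text{for all }x\in\R^3,\ r>0,\ t\le0.
\end{equation}
We write $\omega=\na\times v$. In this class, smallness of the vorticity spreads in space.

\begin{Lemma}\label{lem:spread}
For all $M,R,\epsilon>0$ there is $\delta>0$ with the following property. If $(v,\pi)\in\X$ and $|\omega|\le\delta$ a.e. in $B_1\times(-2,0)$, then all points of $B_R\times[-1,0]$ are regular, and $|\omega|+|\na\omega|\le\epsilon$ there.
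\end{Lemma}
\begin{proof}
Otherwise there are counterexamples $(v^n,\pi^n)$ with $\delta=1/n$, and we may assume that they converge to $(v,\pi)\in\X$. The limit has $\omega=0$ in $B_1\times(-2,0)$.

For a.e. $t\in(-2,0)$, all points at time $t$ are regular for $v$. For such $t$ and any $R'$, the spatial derivatives of $v$ are bounded on $B_{R'}\times(t-\eta,t)$ for some $\eta>0$. Lemma \ref{lem:linear} gives $\omega(\cdot,t)=0$ in $B_{R'}$. So $v(t)$ is harmonic in $\R^3$, and it vanishes by \eqref{morrey}.

Thus $v^n\to0$ in $L^3(B_{R+2}\times(-2,0))$. By \eqref{PD}, for fixed $r\le\frac12$ and uniformly in $z\in B_{R+1}\times[-\frac32,0]$,
\[
C(v^n,r,z)+D(\pi^n,r,z)\le CMr+o(1).
\]
Take $r$ small. By Proposition \ref{prop:CKN}, $v^n,\na v^n,\na^2v^n$ are uniformly bounded on $B_{R+1}\times[-\frac32,0]$ for large $n$. By interpolation $\omega^n\to0$ in $L^2$ on this set. Lemma \ref{lem:linear} now gives $|\omega^n|+|\na\omega^n|\to0$ uniformly on $B_R\times[-1,0]$, a contradiction.
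\end{proof}

\begin{Proposition}\label{prop:BU}
If $(v,\pi)\in\X$ and $v(\cdot,0)=0$, then every point $(x,0)$ is regular.
\end{Proposition}
\begin{proof}
\textbf{Step 1.} A family of expanding regions. The cylinder $Q_1$ contains at least $cr^{-3}$ disjoint cylinders $Q_r((x,0))$, and on one of them $C+D\le CMr$. For small $r$, Proposition \ref{prop:CKN} gives a regular point at time $0$.

Suppose that the closed set of singular points at time $0$ is not empty. After translation and scaling, $B_2\times\{0\}$ consists of regular points, and $(x_*,0)$ is singular for some $x_*$ with $|x_*|=2$. We now reverse time. Then $t\ge0$, $\omega(\cdot,0)=0$, and near regular points
\begin{equation}\label{vort}
|\p_t\omega+\Delta\omega|\le|v||\na\omega|+|\na v||\omega|.
\end{equation}
Choose $t_0\in(0,e^{-2})$ so small that $\overline{B_1}\times[0,t_0]$ consists of regular points and
\begin{equation}\label{core}
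|\omega|+|\na\omega|\le1/16\qquad\text{on }\overline{B_1}\times[0,t_0].
\end{equation}
Further smallness conditions on $t_0$, depending only on $M$, are imposed below. For $0<t<1/e$ set
\[
s(t)=t\log\frac1t,\qquad\varrho(t)=\log\log\frac1t-\log\log\frac1{t_0}.
\]
The function $s$ increases and $\varrho'=-1/s$, so $\varrho$ is decreasing and convex. Since $\varrho(t_0)=0$ and $\varrho(0+)=\infty$, there is $\beta_*\in(0,t_0)$ with $\varrho(\beta_*)=4$. For $\beta_*\le\beta<t_0$ define
\[
\gamma_\beta=\varrho(t+\beta)-|x|^2,\qquad\Omega_\beta=\{0\le t<t_0-\beta,\ \gamma_\beta>0\},\qquad\ell_\beta=\sqrt{\varrho(t+\beta)}-|x|.
\]
On $\Omega_\beta$ we have $\gamma_\beta/4\le\ell_\beta\le2$. We extend $\ell_\beta$ by zero outside $\Omega_\beta$, and we omit the index $\beta$ when it is fixed.

Call $\beta\in(\beta_*,t_0)$ \emph{good} if all points of $\Omega_\beta$ are regular and
\begin{equation}\label{good}
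\ell^2|\omega|+\ell^3|\na\omega|\le1\qquad\text{in }\Omega_\beta.
\end{equation}
By \eqref{core}, $\beta$ is good if $\varrho(\beta)\le1$. We shall show that every $\beta$ is good.

\medskip
\textbf{Step 2.} Decay away from the boundary. We claim that if $\beta$ is good, then
\begin{equation}\label{decay}
|\omega|+|\na\omega|\le t\qquad\text{wherever }t>0\text{ and }\gamma_\beta\ge300\,s(t).
\end{equation}
Constants in this step depend only on $M$. Interior estimates for $-\Delta v=\na\times\omega$ on $B_{\ell/2}(x)$, together with \eqref{morrey} and \eqref{good}, give
\begin{equation}\label{coef}
\ell|v|+\ell^2|\na v|\le C_1\qquad\text{in }\Omega_\beta.
\end{equation}
We use Proposition \ref{prop:carleman} on $[0,t_0-\beta]$, with $\rho(t)=\varrho(t+\beta)$ and $0<\eta\le\beta$. In its notation,
\[
\tau=t+\eta,\qquad\phi=\frac\gamma{16\tau},\qquad e^\psi=\tau^3\phi^{-k}e^\phi.
\]
Let $f=\zeta(\phi/k)\omega$, where $\zeta$ is smooth, vanishes on $(-\infty,2]$ and equals one on $[3,\infty)$. Then $f$ is supported in a compact subset of $\Omega_\beta$ and vanishes at $t=0$, so it is admissible.

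On $\{2k\le\phi\le3k\}$ we have $\ell\ge\tau$. Since $|\rho'|\le1/\tau$, we also have $|\na\phi|^2+|\Delta\phi|+|\p_t\phi|\le C_k\tau^{-2}$ there. By \eqref{vort}, \eqref{good} and \eqref{coef},
\[
|\p_tf+\Delta f|\le C_1\big(\ell^{-1}|\na f|+\ell^{-2}|f|\big)+C_k\tau^{-4}1_{\{2k\le\phi\le3k\}}.
\]
Fix $k=k(M)$ so large that the terms containing $C_1$ are absorbed by the left side of \eqref{carleman}. The last term is bounded after multiplication by $\tau e^\psi$. Since $\ell\le2$ and $\phi^{-2k}e^{2\phi}\ge c_ke^\phi$, letting $\eta\to0$ gives
\begin{equation}\label{gauss}
\int_{\{\gamma>48kt\}}t^8e^{\gamma/(16t)}|\omega|^2\le C.
\end{equation}

Let $t>0$ and $\gamma(x,t)\ge300s(t)$. For $(x',t')\in B_t(x)\times(t,t+t^2)$ we have $\gamma(x',t')\ge\gamma(x,t)-6t$. Hence, for small $t_0$,
\[
\frac{\gamma(x',t')}{t'}\ge\frac{\gamma(x,t)}t-10>48k.
\]
In particular $\ell\ge t$ on this cylinder. By \eqref{coef}, Lemma \ref{lem:linear} applies at scale $t$. With \eqref{gauss} it yields
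\[
(|\omega|+|\na\omega|)(x,t)\le Ct^{-8}e^{-\gamma(x,t)/(32t)}\le Ct^{11/8}.
\]
This proves \eqref{decay} if $t_0$ is small.

\medskip
\textbf{Step 3.} Improvement up to the boundary. Let $\beta$ be good. We claim that every $(x,t)\in\overline{\Omega_\beta}$ is regular and satisfies
\begin{equation}\label{half}
\ell^2|\omega|+\ell^3|\na\omega|\le1/2.
\end{equation}
If $t=0$, this holds because $|x|<2$ and $\omega(\cdot,0)=0$. If $|x|\le1$, it follows from \eqref{core}. If $t>0$ and $\gamma\ge300s(t)$, it follows from \eqref{decay}.

In the remaining case put $s=s(t)>0$. Then $|x|>1$ and $0\le\gamma<300s$, so $\ell\le150s$. Consider the cylinder
\[
Q'=B_s\Big(x-400s\frac x{|x|}\Big)\times(t-s^2,t+s^2).
\]
For small $t_0$ we have $400s<1$, $s^2<t$, and $0.9s\le s(t')\le1.1s$ whenever $|t'-t|<s^2$. For $(x',t')\in Q'$ it follows that
\[
|x|^2-|x'|^2\ge399s,\qquad|\varrho(t'+\beta)-\varrho(t+\beta)|\le\frac{s^2}{0.9s}\le2s.
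\]
(The second inequality is the reason for choosing $\varrho'=-1/s$.) Thus $\gamma(x',t')\ge397s\ge300s(t')$, and \eqref{decay} gives $|\omega|\le1$ on $Q'$.

Let $\delta$ be given by Lemma \ref{lem:spread} with $R=401$ and $\epsilon=\frac12150^{-3}$, and require $s(t_0)^2\le\delta$. Rescale $Q'$ to $B_1\times(-2,0)$, in the original direction of time. The lemma shows that $(x,t)$ is regular and that $s^2|\omega|+s^3|\na\omega|\le\epsilon$ there. This proves \eqref{half}.

\medskip
\textbf{Step 4.} Reaching the singular point. Both $\Omega_\beta$ and $\ell_\beta$ increase as $\beta$ decreases, so the good values form an interval. Suppose that its infimum $\bar\beta$ exceeds $\beta_*$. Passing to the limit shows that $\bar\beta$ is good.

By Step 3, $\overline{\Omega_{\bar\beta}}$ has a compact relative neighborhood of regular points, on which $\omega$ and $\na\omega$ are bounded. This neighborhood contains $\Omega_\beta$ for $\beta$ near $\bar\beta$, and $\ell_\beta\to\ell_{\bar\beta}$ uniformly as $\beta\to\bar\beta$. By \eqref{half}, some $\beta<\bar\beta$ is good, which is absurd. So every $\beta\in(\beta_*,t_0)$ is good.

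Letting $\beta\downarrow\beta_*$ in \eqref{decay}, we obtain $|\omega|\le1$ wherever $t>0$ and $\gamma_{\beta_*}>300s(t)$. For small $r$, on the cylinder $B_r((1-r)x_*)\times(0,2r^2)$ we have
\[
\gamma_{\beta_*}\ge4-2r^2/\beta_*-(2-r)^2\ge r>300\,s(2r^2).
\]
Hence $r^2|\omega|\le\delta$ on this cylinder. Lemma \ref{lem:spread} at scale $r$ shows that $(x_*,0)$ is regular, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:interior}]
If the theorem fails for some $M$, there are solutions $u^n$ satisfying \eqref{typeI} and singular at $(0,0)$, and radii $r_n\le1/n$, with $N(u^n_h(\cdot,0),r_n)\le1/n$. By Lemma \ref{lem:compact}, a subsequence of $r_nu^n(r_nx,r_n^2t)$ converges to some $(v,\pi)\in\X$ that is singular at $(0,0)$ and has $v_h(\cdot,0)=0$ in $B_1$.

Since $\dv v(\cdot,0)=0$, we have $v_3(x,0)=g(x_h)$ in $B_1$, with $g\in L^2(\{|x_h|<\frac12\})$. We blow up a second time. For $v^\lambda=\lambda v(\lambda x,\lambda^2t)$ and fixed $R$,
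\[
\int_{B_R}|v^\lambda(x,0)|^2dx\le2R\int_{|x_h|<\lambda R}|g|^2dx_h\to0\qquad\text{as }\lambda\to0.
\]
By Lemma \ref{lem:compact}, a subsequential limit belongs to $\X$, vanishes at time $0$, and is singular at $(0,0)$. This contradicts Proposition \ref{prop:BU}.
\end{proof}

\subsection{Application to type I singularities}

Theorem \ref{thm:interior} implies that a singularity with the self-similar rate is visible in any two components of the final profile, at every small scale.

\begin{Theorem}
Let $(u,\pi)$ be a suitable weak solution in $Q_1$ with $|u(x,t)|\le M/\sqrt{-t}$. If
\[
\liminf_{r\to0}r^{-2}\int_{B_r}|u_h(x,0)|\,dx=0,
\]
in particular if $u_h(\cdot,0)\in L^3(B_1)$, then $(0,0)$ is regular.
\end{Theorem}
\begin{proof}
By \cite[Lemma 2.5]{AB2}, the pointwise bound implies that $C(u,r,z)$ is bounded uniformly over $Q_r(z)\subset Q_{3/4}$. Iterating \eqref{PD} bounds $D(\pi,r,z)$ uniformly over $Q_r(z)\subset Q_{1/2}$. Since $N(g,r)\le Cr^{-2}\int_{B_r}|g|$, Theorem \ref{thm:interior} applies after rescaling $Q_{1/2}$ to $Q_1$.
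\end{proof}

\section{Appendix}

We prove the Carleman estimate used in Proposition \ref{prop:BU}. The splitting of the operator and the identity \eqref{comm} are those of \cite[Section 6]{ESS}. The weight is adapted to a moving ball, and its singular factor absorbs coefficients that are critical with respect to the distance $\ell$ to the boundary.

\begin{Proposition}\label{prop:carleman}
There are absolute constants $k_0,C$ with the following property. Let $\rho\in C^2([0,t_1])$ be nonnegative, nonincreasing and convex. For $\eta>0$ and $k\ge k_0$ put
\[
\tau=t+\eta,\quad\gamma=\rho(t)-|x|^2,\quad\ell=\sqrt{\rho(t)}-|x|,\quad\phi=\frac\gamma{16\tau},\quad\psi=\phi-k\log\phi+3\log\tau.
\]
Suppose that $f,\na f,\na^2f$ are Lipschitz on $\R^3\times[0,t_1]$, that $f$ is supported in $\{\phi\ge2k\}$, and that $f$ vanishes at $t=0$ and $t=t_1$. Then
\begin{equation}\label{carleman}
k\int\tau^2e^{2\psi}\big(\ell^{-2}|\na f|^2+\ell^{-4}|f|^2\big)\le C\int\tau^2e^{2\psi}|\p_tf+\Delta f|^2.
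\end{equation}
\end{Proposition}
\begin{proof}
Let $J$ be the integral on the right and $W=e^\psi f$. Then $\tau e^\psi(\p_t+\Delta)f=\mathsf SW+\mathsf AW$, where
\[
\mathsf S=\tau\big(\Delta+|\na\psi|^2-\psi_t\big)-\tfrac12,\qquad\mathsf A=\tau\big(\p_t-2\na\psi\cdot\na-\Delta\psi\big)+\tfrac12
\]
are symmetric and skew-symmetric, respectively. Thus $J\ge\|\mathsf SW\|_{L^2}^2+I$ with $I=2\int\mathsf SW\cdot\mathsf AW$. Integration by parts gives
\begin{equation}\label{comm}
\begin{split}
I={}&\int4\tau^2\na^2\psi(\na W,\na W)+\tau|\na W|^2+\mathcal V|W|^2,\\
\mathcal V={}&\tau^2\big(4\na^2\psi(\na\psi,\na\psi)+\psi_{tt}-2\p_t|\na\psi|^2-\Delta^2\psi\big)-\tau\big(|\na\psi|^2-\psi_t\big).
\end{split}
\end{equation}

\textbf{Step 1.} Positivity of $I$. On $\{\phi\ge2k\}$ put
\[
\theta=1-\frac k\phi\in[\tfrac12,1],\qquad g=|\na\phi|^2=\frac{|x|^2}{64\tau^2},\qquad\Lambda=g-\phi_t.
\]
Since $\rho'\le0$, we have $-\phi_t\ge\phi/\tau$. Therefore
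\begin{equation}\label{Lam}
\Lambda=g+|\phi_t|\ge\max\Big(\frac\phi\tau,\ \frac\rho{64\tau^2}\Big).
\end{equation}
We compute
\[
\na\psi=\theta\na\phi,\qquad\na^2\psi=-\frac\theta{8\tau}\,\mathrm{Id}+\frac k{\phi^2}\na\phi\otimes\na\phi,\qquad g_t=-\frac{2g}\tau.
\]
The gradient terms in \eqref{comm} are thus at least $\frac\tau2|\na W|^2\ge0$. The term $3\log\tau$ contributes nothing to $\mathcal V$, and
\[
\mathcal V=\frac{k\tau^2}{\phi^2}(2\theta g-\phi_t)^2+\tau g\Big(3\theta^2-\frac{\theta^3}2\Big)+\frac\theta{16}\Big(\frac\gamma\tau-\rho'+\tau\rho''\Big)+k\tau^2\Delta^2\log\phi.
\]
The first term is at least $k\tau^2\Lambda^2\phi^{-2}$, and the next two are nonnegative. Since $\phi$ is quadratic in $x$, \eqref{Lam} gives
\[
|\Delta^2\log\phi|\le C\big(g^2\phi^{-4}+g\tau^{-1}\phi^{-3}+\tau^{-2}\phi^{-2}\big)\le C\Lambda^2\phi^{-4}.
\]
For $k_0$ large we conclude that
\begin{equation}\label{pos}
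\|\mathsf SW\|_{L^2}^2+\frac k2\int\tau^2\Lambda^2\phi^{-2}|W|^2\le J.
\end{equation}

\textbf{Step 2.} Estimate of the gradient. Let $\mu=\sqrt\rho/\phi$. From $\gamma\le2\ell\sqrt\rho$ and \eqref{Lam},
\begin{equation}\label{mu}
64\tau^2\ell^{-2}\le\mu^2\le64\tau^2\Lambda\phi^{-2},\qquad|\na\mu|^2\le\mu^2\Lambda.
\end{equation}
In particular $\ell^{-2}\le\Lambda$, and \eqref{pos} gives $\int\mu^2\Lambda|W|^2\le CJ/k$. By the definition of $\mathsf S$ we have $|\Delta W|\le\tau^{-1}|\mathsf SW|+C\Lambda|W|$. Integrating by parts in $x$,
\begin{align*}
\int\mu^2|\na W|^2&\le2\int\mu^2|W||\Delta W|+4\int|\na\mu|^2|W|^2\\
&\le C\int\mu^2\Lambda|W|^2+\int\frac{\mu^2}{\tau^2\Lambda}|\mathsf SW|^2\le\frac{CJ}k.
\end{align*}
The last inequality uses \eqref{pos}, \eqref{mu} and $\phi\ge2k$. Finally, $e^{2\psi}|\na f|^2\le2|\na W|^2+2\Lambda|W|^2$, so \eqref{carleman} follows from \eqref{mu}.
\end{proof}

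\end{document}
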